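# The Eisenstein cohomology of Hilbert–Siegel varieties contains every mixed Tate motive over $\mathcal O_F$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caspar, Silliman and Davidescu–Scholl showed that the cohomology of the Hilbert modular variety of a totally real field $F$ contains the Kummer extension of the units of $F$. We prove the analogue in every genus $g$: the top Eisenstein cohomology group of the Hilbert–Siegel variety is built from the regular representation of the unipotent motivic Galois group of $\mathcal O_F$, truncated in degree $g$. The identification is motivic, so it holds for Hodge structures and for Galois representations. We extend Silliman's period formula and irrationality theorem to every genus. The case $F=\mathbb Q$ proves a conjecture of Pal and Payne.

## 1. Introduction

Let $F$ be a totally real field of degree $d\ge 1$, with integers $\mathcal O$, different $\mathfrak d$ and Galois closure $k\subset\mathbb R$. The letter $\sigma$ runs over the $d$ embeddings $F\to k$. Give $L_g=\mathcal O^g\oplus(\mathfrak d^{-1})^g$ its standard alternating form, and put $\Gamma=\mathrm{Sp}(L_g)$.

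Let $Y_g/k$ be the coarse moduli space of principally polarized abelian varieties of dimension $dg$ with real multiplication by $\mathcal O$. Then $Y_g(\mathbb C)=\Gamma\backslash\mathbb H_g^d$ has dimension $N=dg(g+1)/2$. It is a Hilbert modular variety if $g=1$, and it is $\mathcal A_g$ if $F=\mathbb Q$. Put
$$\mathcal H_g=H^{2N-2g}(Y_g,\mathbb Q(N))=H_{2g}^{BM}(Y_g,\mathbb Q).$$
Hecke operators are always divided by their degrees. The subscript "Eis" denotes their common generalized eigenspace of eigenvalue $1$, which is a direct summand.

### Previous results

For $g=1$, the group $\mathcal H_{1,\mathrm{Eis}}$ is an extension of $\mathcal O^\times\otimes\mathbb Q$ by $\bigoplus_\sigma\mathbb Q(1)$, with class proportional to $u\mapsto(\sigma u)_\sigma$. Caspar [Ca] treated $d=2$. Silliman [Si] treated Galois fields of narrow class number one, and deduced a formula for the irrational periods of Eisenstein series. Davidescu and Scholl [DS] treated general Hilbert modular varieties.

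For $F=\mathbb Q$, Looijenga [Lo] found nonsplit Hodge extensions of $\mathbb Q(-n)$ by $\mathbb Q$ in the stable cohomology of the Satake compactification. He reports an independent proof by Nair. Silliman raised the problem of an étale analogue. Brown, Chan, Galatius and Payne [BCGP] deduced from [Lo] that $H^6(\mathcal A_3)$ is nonsplit.

Brown, Panzer and Portner [BPP] embedded the motivic Lie algebra of $\mathbb Z$ in $\bigoplus_gW_0H_c^{2g}(\mathcal A_g)$. Pal and Payne then conjectured that the truncated motivic Hopf algebra is a subquotient of the mixed Hodge structure $H^{g(g-1)}(\mathcal A_g)$ [PP, Conjecture 1.7]. They proved the corresponding dimension bounds for all $g$, and the conjecture for $g\le4$.

Franke [Fr] described the Eisenstein summand of a general arithmetic group as a vector space. What is new below is its motivic structure, including the iterated extensions of every length.

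### New results

The category $MT(\mathcal O)$ of mixed Tate motives over $\mathcal O$ is the category of finite-dimensional graded comodules over a Hopf algebra $\mathcal U=\bigoplus_n\mathcal U_n$ [DG]. This is a shuffle algebra on its spaces of primitives
$$E_n=\mathrm{Ext}^1_{MT(\mathcal O)}(\mathbb Q,\mathbb Q(n))=K_{2n-1}(\mathcal O)\otimes\mathbb Q .$$
By Dirichlet and Borel [Bo], $\dim E_1=d-1$, $\dim E_n=d$ for odd $n\ge3$, and $E_n=0$ for even $n$. Put $u_n=\dim\mathcal U_n$, so that $\sum u_nt^n=(1-\sum\dim E_n\,t^n)^{-1}$.

Let $\mathcal P_g=\mathcal U_{\le g}(g)$ be the truncated regular comodule, twisted so that
$$\mathrm{Gr}^W_{-2j}\mathcal P_g=\mathcal U_{g-j}\otimes\mathbb Q(j)\qquad(0\le j\le g).$$
Let $\mathcal P_g^\sigma$ be its base change to $k$ along $\sigma$. Let $\mathcal E_g\subset\bigoplus_\sigma\mathcal P_g^\sigma$ be the fibre product of the $\mathcal P_g^\sigma$ over their common quotient $\mathcal U_g\otimes\mathbb Q(0)$.

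**Theorem A.** *For every $F$ and every $g\ge1$ there is a morphism $\mathsf M^c(Y_g)\to\bigoplus_\sigma\mathcal P_g^\sigma[2g]$ of rational Voevodsky motives over $k$ whose realization restricts to an isomorphism*
$$\phi:\mathcal H_{g,\mathrm{Eis}}\xrightarrow{\ \sim\ }\mathcal E_g .$$
*In particular, $\phi$ is an isomorphism of mixed Hodge structures and, with $\mathbb Q_\ell$-coefficients, of $\mathrm{Gal}(\bar k/k)$-modules. Moreover $H^i(Y_g)_{\mathrm{Eis}}=0$ for $i>2N-2g$.*

Inverting the projection to the weight-zero quotient gives an isomorphism
$$\mathrm{Eis}:\mathcal U_g\otimes\mathbb C\xrightarrow{\ \sim\ }\mathrm{Fil}^NH^{2N-2g}(Y_g,\mathbb C)_{\mathrm{Eis}}.$$
Let $\lambda_{i,\sigma}$, for $1\le i\le g$, be the Chern classes of the $\sigma$-component of the Lie algebra of the universal abelian scheme. Let $\lambda_\sigma^*\in H^{2N-2g}(Y_g,\mathbb Q(N-g))$ be the product of all the $\lambda_{i,\sigma'}$ other than $\lambda_{g,\sigma}$. Let $r_\sigma:E_g\to\mathbb C/\mathbb Q(g)$ be the Hodge realization at $\sigma$, that is, the Beilinson regulator.

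**Theorem B.**

(a) *For $\xi\in K_{2g-1}(\mathcal O)\otimes\mathbb Q$, with a sign independent of $\xi$,*
$$\mathrm{Eis}(\xi)\equiv\pm\frac{2^{dg-1}}{\zeta_F(-1)\zeta_F(-3)\cdots\zeta_F(1-2g)}\sum_\sigma r_\sigma(\xi)\,\lambda_\sigma^*\pmod{\mathcal H_g}.$$

(b) *For $0\ne\xi\in\mathcal U_g\otimes\mathbb C$, no nonzero multiple of $\mathrm{Eis}(\xi)$ has rational periods, or even real periods.*

For $g=1$, the motive $\mathcal E_1$ is the Kummer extension above, and Theorem B has the form of Silliman's main theorem. Our normalizations differ from his by powers of $2$.

**Corollary C.**

(a) *Every object of $MT(\mathcal O)$ with weights in $[-2g,0]$, realized at any $\sigma$, is a subquotient of a sum of Tate twists of $H^{2N-2g}(Y_g)$.*

(b) *The Pal–Payne conjecture holds for all $g$. More strongly, for $F=\mathbb Q$, the object $\mathcal U_{\le g}(-g(g-1)/2)$ is a direct summand of $H^{g(g-1)}(\mathcal A_g)$, as a Hodge structure and as a $\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$-module. Its lowest weight part is spanned by $\lambda_1\cdots\lambda_{g-1}$.*

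(c) *Every multiple zeta value of weight $\le g$ is a $\mathbb Q[(2\pi i)^{\pm1}]$-linear combination of periods of $H^{g(g-1)}(\mathcal A_g)$.*

### Method

Along the toroidal boundary, the Lie algebra of the degenerating abelian variety contains the cocharacter lattice of its toric part. Looijenga and Silliman used this structure to compute simple extensions.

We construct a Tate motive $\mathsf M_g$ which is universal for this structure, using the categories of Clausen and Ørsnes Jansen [CJ]. We then show that the Eisenstein part of $H_{2g}(\mathsf M_g)$ is an injective object, so no iterated period has to be computed. Injectivity follows from a vanishing line of slope two. A similar line is used for $\mathrm{GL}_n(F)$ by Kupers, Rudenko and Sierra [KRS]. Section 3 is modelled on Franke's theorem, but has a different proof.

## 2. Mixed Tate motives

Motives are covariant, have rational coefficients, and form a stable $\infty$-category. For their realizations see [Hu].

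We use the following facts [Le], [DG, §§1–2]. The thick subcategory generated by the $\mathbb Q(n)$ over $F$ is $D^b(MT(F))$. We work in its ind-completion and write $H_i$ for homology objects. In both $MT(F)$ and $MT(\mathcal O)$, the groups $\mathrm{Ext}^i$ vanish for $i\ge2$. The functors $\omega_j(V)=\mathrm{Hom}(\mathbb Q(j),\mathrm{Gr}^W_{-2j}V)$ are exact. The $t$-structure also exists over $\operatorname{Spec}\mathcal O$, and base change to $F$ takes its heart into $MT(\mathcal O)$ [Sc].

The group $\operatorname{Spec}\mathcal U$ is free pro-unipotent. Hence the surjection onto it from the corresponding group for $F$ has a graded section. We fix one, and obtain an exact tensor functor
$$\rho:MT(F)\to MT(\mathcal O)$$
which is the identity on $MT(\mathcal O)$. We extend $\rho$ to the ind-completed derived categories.

**Lemma 2.1.** *Let $H\in MT(\mathcal O)$ have weights $\le0$ and socle $\mathbb Q(g)$. If $\mathrm{Ext}^1_{MT(\mathcal O)}(\mathbb Q(j),H)=0$ for all $j\ge0$, then $H\cong\mathcal P_g$.*

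*Proof.* For $V$ of weights $\le0$ we have $\mathrm{Hom}(V,\mathcal P_g)=\omega_g(V)^\vee$. So $\mathcal P_g$ is the injective hull of $\mathbb Q(g)$ in the category of objects of weights $\le0$. The hypotheses say the same of $H$. ∎

Note also that $W_{-2}\mathcal P_g=\mathcal P_{g-1}(1)$.

**Lemma 2.2.**

(a) *Every nonzero subspace of the $\ell$-adic realization of $\mathcal P_g^\sigma$ that is stable under an open subgroup of $\mathrm{Gal}(\bar k/k)$ contains $\mathbb Q_\ell(g)$.*

(b) *$\mathrm{Fil}^0\mathcal E_{g,\mathbb C}\cap\mathcal E_{g,\mathbb R}=0$.*

*Proof.* For $k'/k$ finite, the regulators
$$E_n\otimes\mathbb Q_\ell\to H^1(k',\mathbb Q_\ell(n)),\qquad E_n\otimes\mathbb R\to\bigoplus_\sigma\mathbb C/\mathbb R(n)$$
are injective. The first statement is due to Kummer and Soulé [So], and the second to Dirichlet, Borel and Beilinson [Bu].

Let $C$ be $\mathbb Q_\ell$ or $\mathbb R$, and let $x\in\omega_j(\mathcal P_g)\otimes C$ with $j<g$. Suppose that $x$ lifts to a morphism from $C(j)$ to the realization of $\mathcal P_g$. In the real case, suppose this at every $\sigma$. For both parts it suffices to show that $x=0$.

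Suppose $x$ lifts to $\mathrm{Hom}(\mathbb Q(j),\mathcal P_g/W_{-2j-2n})\otimes C$, as it does for $n=1$. The obstruction to replacing $n$ by $n+1$ lies in $E_n\otimes\omega_{j+n}(\mathcal P_g)\otimes C$. Lifts are unique for weight reasons, so the regulator of this obstruction vanishes. Hence the obstruction vanishes. By induction, $x$ comes from $\mathrm{Hom}(\mathbb Q(j),\mathcal P_g)\otimes C=0$. ∎

## 3. The reductive Borel–Serre compactification

Let $G$ be a product of groups $\mathrm{GL}_r$ and $\mathrm{Sp}_{2s}$ over $F$. Let $K_f\subset G(\mathbb A_f)$ be the stabilizer of the lattices $\mathcal O^r$ and $L_s$. Let $K_\infty$ be the standard maximal compact subgroup of $G(F\otimes\mathbb R)$, which is disconnected for $\mathrm{GL}_r$. Put
$$[G]=G(F)\backslash G(\mathbb A)^1,\qquad X_G=[G]/K_\infty K_f,$$
and let $\widehat X_G$ be the reductive Borel–Serre compactification. Orbifold points are handled by passing to a neat level and taking invariants. By the Iwasawa decomposition, the closed boundary stratum of a standard parabolic $P=MU$ is $\widehat X_M$.

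Let $\mathfrak s_G$ be the tangent space of the symmetric space. A differential form on $X_G$ is a $K_\infty$-equivariant function $[G]/K_f\to\bigwedge\mathfrak s_G^*$. Its mean value $\Pi_G(\alpha)$ lies in the space $\mathrm{Inv}_G=(\bigwedge\mathfrak s_G^*)^{K_\infty}$ of invariant forms.

Call a smooth form *basic* if, near each boundary point, it is pulled back from the stratum of that point by the geodesic projection. Basic forms are bounded, and they restrict to basic forms on closed strata. They form a fine resolution of $\mathbb R$ on $\widehat X_G$: their stalks are the de Rham stalks of the strata, and basic partitions of unity exist (cf. [GHM]).

We use two published results.

**(Z)** For large finite $p$, the forms $\alpha$ with $\alpha$ and $d\alpha$ locally $L^p$ on $\widehat X_G$ also form a fine resolution of $\mathbb R$ [Zu, Theorem 1 and its proof]. The centre of $G$ contributes only a compact flat factor in a finite cover, which does not affect this local statement.

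**(E)** Let $G$ be $\mathrm{SL}_n$ or $\mathrm{Sp}_{2n}$, and let $P=MU$ be a maximal parabolic. Let $a_t$ be the $\mathbb Q$-split central one-parameter subgroup of $M$, tending to the stratum of $P$ as $t\to+\infty$. Then at any finite level, $[U]a_t$ equidistributes in $[G]$ as $t\to-\infty$. This is the equidistribution of expanding horospheres [KM, Proposition 2.2.1], combined with strong approximation.

**Proposition 3.1.**

(a) *The eigenvalues of Hecke operators on $H^*(\widehat X_G)$ have modulus $\le1$.*

(b) *The map $\Pi_G$ induces an isomorphism $H^*(\widehat X_G,\mathbb R)_{\mathrm{Eis}}\cong\mathrm{Inv}_G$. The Eisenstein part may be defined using any family of double cosets that generates $G(\mathbb A_f)$.*

(c) *The Hecke operators of $G$ and of a standard Levi subgroup $M$ define the same Eisenstein part of $H^*(\widehat X_M)$. On Eisenstein parts, restriction to $\widehat X_M$ is the restriction map $\mathrm{Inv}_G\to\mathrm{Inv}_M$.*

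*Proof.* By (Z), the $L^p$-cohomology is finite-dimensional, so the exact forms are a closed subspace. By uniform convexity, each class has a unique representative of least $L^p$-norm. A Hecke operator is an average of right translations, and so is a contraction. This proves (a), and shows that its generalized $1$-eigenspace consists of fixed vectors.

Suppose a class is fixed by a generating family of double cosets. Then its least representative $\alpha$ is fixed too. By strict convexity, $\alpha$ equals each of the translates being averaged, so it is $G(\mathbb A_f)$-invariant. Since $G(F)$ is dense in $G(F\otimes\mathbb R)$, the function $\alpha$ is constant.

Conversely, invariant forms are closed, bounded and Hecke-fixed. They are parallel, so Stokes' theorem on a complete manifold gives $\Pi_G(d\beta)=0$ whenever $\beta,d\beta\in L^1$. This proves (b).

By the Iwasawa decomposition, a Hecke operator of $G$ acts on $H^*(\widehat X_M)$ as a convex combination of Hecke operators of $M$. Every Hecke operator of $M$ occurs in some such combination. The operators of $M$ commute, so (a) gives the first assertion of (c).

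For the second assertion we may assume that $G$ has one factor and that $P$ is maximal. For a closed basic form $\alpha$, put
$$\alpha_t(m)=\int_{[U]}\alpha(uma_t)\,du\,\Big|_{\mathfrak s_M}\qquad(m\in[M]).$$
These are the slices of a bounded closed form on $X_M\times\mathbb R$. Any two therefore differ by the differential of a bounded form, and $\Pi_M(\alpha_t)$ is independent of $t$.

As $t\to+\infty$, the forms $\alpha_t$ tend pointwise to $\alpha|_{X_M}$, because $\alpha$ is basic. As $t\to-\infty$, the value $\alpha_t(m)$ tends by (E) to the mean of $\alpha|_{\mathfrak s_M}$ over $[G^{\mathrm{der}}]m$. The group $M(\mathbb A)^1$ maps onto $G(\mathbb A)^1/G^{\mathrm{der}}(\mathbb A)$. So dominated convergence gives $\Pi_M(\alpha|_{X_M})=\Pi_G(\alpha)|_{\mathfrak s_M}$. ∎

The inclusions $\widehat X_{\mathrm{GL}_a}\times\widehat X_{\mathrm{GL}_b}\subset\widehat X_{\mathrm{GL}_{a+b}}$ make
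$$R=\bigoplus_{n\ge0}R_n,\qquad R_n=H_*(\widehat X_{\mathrm{GL}_n},\mathbb Q)_{\mathrm{Eis}},$$
an algebra, bigraded by *rank* $n$ and degree $i$. The *excess* of a bidegree $(n,i)$ is $i-2n$. Let $\theta\in R_{1,0}$ be the element of augmentation $1$.

**Lemma 3.2.** *The element $\theta$ is a central non-zero-divisor. The quotient $\bar R=R/\theta R$ lies in excess $\ge-1$, and $\dim\bar R_{n,2n-1}=\dim E_n$.*

*Proof.* By the classical computation of $H^*(\mathrm U(n)/\mathrm O(n),\mathbb R)$, the algebra $\mathrm{Inv}_{\mathrm{GL}_n}$ is exterior on the forms $\mathrm{tr}(x_\sigma^{2m-1})$ with $m\le n$ odd, subject to the one relation $\sum_\sigma\mathrm{tr}(x_\sigma)=0$. These trace forms are additive on block diagonal matrices, and they vanish for $m>n$.

Let $Q_m$ be the dual of the space of generators of degree $2m-1$, so that $\dim Q_m=\dim E_m$. By Proposition 3.1, $R\otimes\mathbb R$ is the subalgebra
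$$\bigoplus_n\textstyle\bigwedge(Q_1\oplus\dots\oplus Q_n)\,\theta^n\ \subset\ \bigwedge\big(\bigoplus_mQ_m\big)[\theta].$$
For $n\ge1$, a basis of $\bar R_n\otimes\mathbb R$ is given by the monomials that involve $Q_n$. The lemma follows. ∎

Let $B$ be a bigraded $R$-module on which $\theta$ is injective, and put $\bar B=B/\theta B$. Change of rings gives
$$\mathrm{Tor}^R(\mathbb Q,B)=\mathrm{Tor}^{\bar R}(\mathbb Q,\bar B)=H\Big(\bigoplus_{l\ge0}(\bar R_{>0}[1])^{\otimes l}\otimes\bar B\Big).\tag{3.1}$$
We compute excess here using the total degree. The factors $\bar R_{>0}[1]$ then have excess $\ge0$.

For $I=\{i_1<\dots<i_l\}\subset\{1,\dots,g\}$, put $i_0=0$, $r_a=i_a-i_{a-1}$ and $s=g-i_l$.

**Proposition 3.3.** *We have $H_i^{BM}(Y_g)_{\mathrm{Eis}}=0$ for $i<2g$, and $\dim\mathcal H_{g,\mathrm{Eis}}\le\dim\mathcal E_g$.*

*Proof.* The boundary of $\widehat X_{\mathrm{Sp}_{2g}}$ is a union of $g$ closed strata. Their intersection indexed by $I$ is the stratum of $\mathrm{GL}_{r_1}\times\dots\times\mathrm{GL}_{r_l}\times\mathrm{Sp}_{2s}$. The resulting Mayer–Vietoris spectral sequence for $H_*^{BM}(Y_g)$ is Hecke-equivariant. By Proposition 3.1, the Eisenstein part of its $E^1$-page is the rank $g$ part of the bar complex for $\mathrm{Tor}^R(\mathbb Q,B)$, where $B_s=H_*(\widehat X_{\mathrm{Sp}_{2s}})_{\mathrm{Eis}}$.

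The space $\mathrm{Inv}_{\mathrm{Sp}_{2s}}$ is the cohomology of a product of $d$ Lagrangian Grassmannians. It has a basis of squarefree monomials in the $\lambda_{i,\sigma}$ with $i\le s$. Restriction to $\mathrm{Sp}_{2s-2}$ sets each $\lambda_{s,\sigma}$ equal to $0$.

So $\theta$ is injective on $B$, and $\bar B$ has excess $\ge0$. Its part of excess $0$ has dimension $1$ in rank $0$ and dimension $d$ in each positive rank. In rank $g$, the complex (3.1) therefore vanishes below degree $2g$. In degree $2g$ it has dimension $u_g+d(u_0+\dots+u_{g-1})=\dim\mathcal E_g$. ∎

## 4. A universal motive

Following [CJ], let $\mathcal V_n(S)$ be the category of finite lists of nonzero vector bundles on a scheme $S$, of constant ranks with sum $n$. A morphism $x\to y$ consists of a filtration by subbundles on each entry of $y$, together with an identification of the resulting list of graded pieces with $x$. Concatenation is a strictly associative product. We use a model of vector bundles with strictly functorial pullback.

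A presheaf of categories $\mathcal F$ on smooth $F$-schemes has a motive $\mathsf M(\mathcal F)$, obtained from the rational chains on its nerve.

**Lemma 4.1.** *The inclusion of one-element lists induces an isomorphism $\mathsf M(B\mathrm{GL}_n)\cong\mathsf M(\mathcal V_n)$, under which direct sum corresponds to concatenation. The same holds over $\mathcal O$.*

*Proof.* Let $\mathcal V_n'$ be the category of rank $n$ bundles with a flag, whose morphisms are isomorphisms that coarsen the flag. Forgetting the flag is adjoint to the inclusion of $B\mathrm{GL}_n$, so that inclusion is a homotopy equivalence. Taking graded pieces gives a functor $\mathcal V'_n\to\mathcal V_n$.

A nerve is equivalent to the realization of the simplicial groupoid of chains of morphisms. Sort the chains by their types, which are chains $P_0\subset\dots\subset P_m$ of standard parabolics. On each type our functor is, Zariski locally, $BP_0\to B(P_0/U_{P_m})$. This is an $\mathbb A^1$-equivalence, because $P_0\to P_0/U_{P_m}$ is a trivial affine space bundle.

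The assertion on products follows from the natural morphism $(V,W)\to(V\oplus W)$. ∎

Monomials in the Chern classes $c_1,\dots,c_n$ thus give the usual decomposition
$$\mathsf M(\mathcal V_n)=\bigoplus_{\text{monomials}}\mathbb Q(w)[2w],\tag{4.1}$$
where $w$ is the weighted degree of the monomial. Adding a trivial line bundle identifies $\mathsf M(\mathcal V_{n-1})$ with the summands whose monomial is not divisible by $c_n$.

Let $\mathcal L_n$ be the category of objects of $\mathcal V_n(F)$ with an $\mathcal O$-lattice in each entry. For a morphism we require that the lattices of the source are induced by those of the target. Thus $\mathcal L_n\simeq\mathcal V_n(\mathcal O)$. Regard $\mathcal L_n$ as a constant presheaf, and put
$$\mathcal W_I=\mathcal L_{r_1}\times\dots\times\mathcal L_{r_l}\times\mathcal V_s\qquad(I\subset\{1,\dots,g\}).$$
For $I'\subset I$ there is a functor $\mathcal W_I\to\mathcal W_{I'}$. It concatenates adjacent blocks, and forgets the lattices in any blocks that join the last factor. These functors form a strictly commutative cube. Define
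$$\mathsf M_g=\mathrm{Cone}\Big(\operatorname*{hocolim}_{I\ne\emptyset}\mathsf M(\mathcal W_I)\to\mathsf M(\mathcal V_g)\Big).$$

### Hecke operators

A simplex in the nerve of $\mathcal L_n$ is a simplex for $\mathcal V_n(F)$ together with lattices at its last vertex. So a simplex of $\mathcal W_I(S)$ carries a list of lattices $\Lambda_1,\Lambda_2,\dots$, of ranks $n_1,n_2,\dots$, obtained by reading its $\mathcal L$-blocks in order. For a prime $\mathfrak p$ of norm $q$, define on rational chains
$$D_{\mathfrak p}[\Lambda_1,\Lambda_2,\dots]=\sum_iq^{-(n_1+\dots+n_i)}\sum_{\Lambda_i/\Lambda'\cong\mathcal O/\mathfrak p}\big([\dots,\Lambda',\dots]-[\dots,\Lambda_i,\dots]\big),$$
leaving all other data unchanged.

Consider a filtered lattice whose graded pieces have ranks $m_1,\dots,m_h$. A sublattice of index $\mathfrak p$ changes exactly one graded piece. A given index $\mathfrak p$ sublattice of the $i$-th piece arises from exactly $q^{m_{i+1}+\dots+m_h}$ sublattices of the whole. Hence $D_{\mathfrak p}$ commutes with the last face map, and it plainly commutes with the other simplicial operators.

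It also commutes with the maps of the cube, since the terms that modify a forgotten lattice cancel. So the $D_{\mathfrak p}$ are commuting endomorphisms of $\mathsf M_g$. In this section, "Eis" denotes their common generalized kernel. The next lemma shows that this agrees with the earlier usage.

**Lemma 4.2.** *There is an isomorphism of algebras $\bigoplus_nH_*(\mathcal L_n,\mathbb Q)\cong\bigoplus_nH_*(\widehat X_{\mathrm{GL}_n},\mathbb Q)$. In each positive rank it takes $D_{\mathfrak p}$ to a positive multiple of $T_{\mathfrak p}-1$, where $T_{\mathfrak p}$ is the Hecke operator of index $\mathfrak p$ sublattices.*

*Proof.* Lists of lattices on the graded pieces of a flag with stabilizer $P$ are parametrized by $U_P(F)\backslash\mathrm{GL}_n(\mathbb A_f)/K_f$. Replacing $K_f$ by a compact open subgroup $K$ defines a tower of categories $\mathcal L_n(K)$. The count above shows that $D_{\mathfrak p}$ is a positive multiple of $T_{\mathfrak p}-1$ for this tower.

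For neat $K$, the category $\mathcal L_n(K)$ is a disjoint union of the categories $\mathrm{RBS}_\Delta$ of [OJ] and [CJ], one for each component $\Delta\backslash\mathbb D$ of the locally symmetric space. These papers prove that $|\mathrm{RBS}_\Delta|\simeq\Delta\backslash\widehat{\mathbb D}$. We describe a comparison whose naturality is visible.

Let $\Omega_P$ be the quotient by $\Delta\cap U_P$ of the union of the strata of $\widehat{\mathbb D}$ indexed by parabolics containing $P$. It is a contravariant functor of $P\in\mathrm{RBS}_\Delta$, and it is contractible by the geodesic action. It maps to $\Delta\backslash\widehat{\mathbb D}$ by a local homeomorphism. The fibres over a point in the stratum of $P'$ form the functor represented by $P'$. Hence both maps
$$|\mathrm{RBS}_\Delta|\leftarrow\operatorname*{hocolim}_P\Omega_P\to\Delta\backslash\widehat{\mathbb D}$$
are homology equivalences.

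This construction is natural in $K$ and equivariant for $\mathrm{GL}_n(\mathbb A_f)$. Over a closed stratum it restricts to the same construction for the Levi subgroup. Taking coinvariants under $K_f/K$ proves the lemma. ∎

By Lemmas 4.1 and 4.2, each $H_i(\mathsf M_g)$ has finite rank and weights $\le0$, and it vanishes for $i<0$. It lies in $MT(\mathcal O)$, because the cube is defined over $\mathcal O$.

**Proposition 4.3.** *There is an isomorphism $H_{2g}(\mathsf M_g)_{\mathrm{Eis}}\cong\mathcal P_g$ under which the map from $H_{2g}(\mathsf M(\mathcal V_g))$ is $c_g$, with values in $\mathbb Q(g)\subset\mathcal P_g$.*

*Proof.* Put $H=H_{2g}(\mathsf M_g)_{\mathrm{Eis}}$. Fix $j\ge0$, and let $\Phi_i(V)=\mathrm{Hom}(\mathbb Q(j)[i],\rho V)$. We insert $\rho$ because the $D_{\mathfrak p}$ are defined only over $F$. There are $D_{\mathfrak p}$-equivariant exact sequences
$$0\to\mathrm{Ext}^1_{MT(\mathcal O)}(\mathbb Q(j),H_{i+1}\mathsf M_g)\to\Phi_i(\mathsf M_g)\to\mathrm{Hom}(\mathbb Q(j),H_i\mathsf M_g)\to0.\tag{4.2}$$

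*Step 1: a spectral sequence.* Put $B_s=\Phi_*(\mathsf M(\mathcal V_s))$. Filtering the cube by $|I|$ gives
$$E^1_l=\bigoplus_{|I|=l}H_*(\mathcal L_{r_1})\otimes\dots\otimes H_*(\mathcal L_{r_l})\otimes B_s\ \Longrightarrow\ \Phi_*(\mathsf M_g).$$
The terms are finite-dimensional in each degree, so we may take Eisenstein parts.

On each summand, $D_{\mathfrak p}$ is a positive linear combination of the operators $T_{\mathfrak p}-1$ on the first $l$ factors. By Proposition 3.1(a), the nonzero eigenvalues of these operators have negative real part. The double cosets $T_{\mathfrak p}$ generate $\mathrm{GL}_r(\mathbb A_f)$. So the Eisenstein part of the summand is $R_{r_1}\otimes\dots\otimes R_{r_l}\otimes B_s$. The differential $d^1$ is the bar differential. Hence $E^2_{\mathrm{Eis}}$ is the rank $g$ part of $\mathrm{Tor}^R(\mathbb Q,B)$.

*Step 2: the module $\bar B$.* The element $\theta$ acts by adding a trivial line bundle. By (4.1), it is injective on $B$, and $\bar B_s$ is the sum of the groups $\Phi_*(\mathbb Q(w)[2w])$ over the monomials divisible by $c_s$. Here $c_0=1$.

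Such a group is $\mathbb Q$ in degree $2w$ if $w=j$. It is $E_{w-j}$ in degree $2w-1$ if $w>j$, and it is zero if $w<j$. Monomials with $w>s$ therefore contribute only in excess $\ge1$. So the part of $\bar B$ of excess $\le0$ consists of:

- a line $\mathbb Qb$ in rank $j$ and excess $0$;
- for each $n\ge1$, a copy of $E_n$ in rank $j+n$ and excess $-1$.

*Step 3: the map $\bar R_{n,2n-1}\to E_n$, $a\mapsto ab$, is bijective.* For any $r$, a class $a\in H_{2n-1}(\mathcal L_r)$ gives a morphism
$$\mathbb Q[2n-1]\to\mathsf M(\mathcal V_r)\xrightarrow{c_n}\mathbb Q(n)[2n].$$
Let $\kappa(a)\in E_n$ be its image under $\rho$. For $r=n$, the Whitney formula for top Chern classes gives $ab=\pm\kappa(a)$.

For large $r$, the map $\kappa$ is surjective. Indeed, on Hurewicz images in $H_{2n-1}(\mathrm{GL}_r(\mathcal O))$ it is the motivic Chern class map of $K_{2n-1}(\mathcal O)$, which is $\pm(n-1)!$ times the Chern character.

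The map $\kappa$ factors through $H_{2n-1}(\mathcal V_r(F))$, so it kills the image of every $D_{\mathfrak p}$. Hence it is already surjective on $R_{r,2n-1}$. By Lemma 3.2 we have $R_{r,2n-1}=\theta^{r-n}R_{n,2n-1}$, and also $\kappa(\theta a)=\kappa(a)$. So $\bar R_{n,2n-1}\to E_n$ is surjective. The two sides have the same dimension.

*Step 4: vanishing.* The map $\bar R\to\bar B$, $a\mapsto ab$, preserves excess. By Steps 2 and 3, its kernel has excess $\ge0$ and its cokernel has excess $\ge1$. So the homology of its cone has excess $\ge1$. By the bar complex (3.1), the same holds for $\mathrm{Tor}^{\bar R}(\mathbb Q,\text{cone})$.

Thus, in excess $\le0$, the group $\mathrm{Tor}^R(\mathbb Q,B)$ is spanned by $b$, which has rank $j$ and excess $0$. By Step 1, $\Phi_{2g-1}(\mathsf M_g)_{\mathrm{Eis}}=0$ for all $j\ge 0$, and $\Phi_{2g}(\mathsf M_g)_{\mathrm{Eis}}=0$ for $j\ne g$. Now (4.2) gives
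$$\mathrm{Ext}^1_{MT(\mathcal O)}(\mathbb Q(j),H)=0\quad(j\ge0),\qquad\mathrm{Hom}(\mathbb Q(j),H)=0\quad(j\ne g).$$

*Step 5: the socle.* Repeat Steps 1 and 2 with $\omega_gH_*$ in place of $\Phi_*$. Now $\bar B_s$ lies in degree $2g$, so it has excess $2(g-s)$. In rank $g$, the terms of (3.1) with $l\ge1$ have $s<g$, and therefore have degree $\ge2g+2$.

Hence $\omega_g(H)=\bar B_g=\mathbb Q$, and the map to it from $\omega_gH_{2g}\mathsf M(\mathcal V_g)$ is $c_g$. Since $H_{2g}\mathsf M(\mathcal V_g)$ is a sum of copies of $\mathbb Q(g)$, the socle of $H$ is $\mathbb Q(g)$. Lemma 2.1 finishes the proof. ∎

The bounded complex $\tau_{\le2g}\mathsf M_g$ is the sum of its shifted homology objects, because $\mathrm{Ext}^{\ge2}=0$. We fix a morphism
$$\pi:\mathsf M_g\to\mathcal P_g[2g]$$
over $F$ which induces the projection onto $H_{2g}(\mathsf M_g)_{\mathrm{Eis}}$. Its restriction to $\mathsf M(\mathcal V_g)$ is $c_g$, since that motive has only even homology.

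## 5. The map from the Hilbert–Siegel variety

Fix $m\ge3$, and put $Y'=\Gamma(m)\backslash\mathbb H_g^d$. We use the following facts on toroidal compactifications [AMRT], [FC], [La].

For a saturated isotropic submodule $\Lambda\subset L_g$, let $C(\Lambda)\subset\mathrm{Sym}^2_{\mathcal O}\Lambda\otimes\mathbb R$ be the cone of totally positive definite tensors. Choose a $\Gamma$-admissible fan $\Sigma$ on $\bigcup_\Lambda C(\Lambda)$ such that the compactification $X$ of $Y'$ is smooth and projective, with strict normal crossing boundary. The universal family extends to a semi-abelian scheme $A/X$ with $\mathcal O$-action. Let $V_\sigma$ be the rank $g$ bundle $(\mathrm{Lie}\,A)_\sigma$.

Let $\mathcal Z$ be the poset of closed boundary strata, ordered by reverse inclusion. Its nerve is the quotient by $\Gamma(m)$ of the nerve of $\Sigma\setminus\{0\}$. Suppose that $Z\in\mathcal Z$ corresponds to a cone whose interior lies in $C(\Lambda)$. Then $A|_Z$ contains a split torus with cocharacter module $\Lambda_Z\cong\Lambda$, equal to the toric part at the generic point. This gives a subbundle $\Lambda_Z\otimes_{\mathcal O,\sigma}\mathcal O_Z\subset V_\sigma|_Z$. For $Z'\subset Z$, the inclusion of tori is given by the saturated inclusion $\Lambda_Z\subset\Lambda_{Z'}$.

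All these data are defined over some finite Galois extension $k'/k$.

**Proposition 5.1.** *There are morphisms $\mathsf M^c(Y')\to\mathcal P_g^\sigma[2g]$ over $k'$ whose realizations $\phi^\sigma:H^{BM}_{2g}(Y')\to\mathcal P_g^\sigma$ have the following properties.*

(i) *On the image of $H_{2g}(X)$, the map $\phi^\sigma$ is evaluation of $c_g(V_\sigma)$, with values in $\mathbb Q(g)$.*

(ii) *The induced map to $\mathrm{Gr}^W_0\mathcal P^\sigma_g=\mathcal U_g$ is surjective and independent of $\sigma$.*

*Proof.* *Construction.* Let $\mathcal C$ be the poset of chains $c=(Z_0\supsetneq\dots\supsetneq Z_h)$ of strata, with an arrow from each chain to each of its subchains. Put $Z_c=Z_h$, and put $Z_\emptyset=X$ for the empty chain. By descent for closed covers,
$$\mathsf M^c(Y')=\mathrm{Cone}\Big(\operatorname*{hocolim}_{c\ne\emptyset}\mathsf M(Z_c)\to\mathsf M(X)\Big).$$

Let $\Lambda_1\subsetneq\dots\subsetneq\Lambda_l$ be the distinct modules among the $\Lambda_{Z_i}$, and let $I(c)$ be the set of their ranks. Regarding $Z_c$ as an $F$-scheme through $\sigma$, we have the object
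$$\big((\Lambda_1),(\Lambda_2/\Lambda_1),\dots,(\Lambda_l/\Lambda_{l-1}),\,(V_\sigma|_{Z_c}/\Lambda_l\otimes\mathcal O_{Z_c})\big)\in\mathcal W_{I(c)}(Z_c).$$
For $c'\subset c$, the filtration gives a morphism in $\mathcal W_{I(c')}(Z_c)$ from the image of this object to the restriction of the object for $c'$. These morphisms are compatible with composition.

They therefore define a map of Grothendieck constructions $\int_cZ_c\to\int_I\mathcal W_I$, which takes nonempty chains to nonempty sets. By Thomason's theorem, Grothendieck constructions compute homotopy colimits. So we obtain a morphism $\mathsf M^c(Y')\to\mathsf M_g^\sigma$, which we compose with $\pi$. Its restriction to $\mathsf M(X)$ is $c_g(V_\sigma)$. This proves (i).

*Reduction of (ii).* Put $\mathcal G=\int_{I\ne\emptyset}\mathcal L_{r_1}\times\dots\times\mathcal L_{r_l}$. Collapsing each $Z_c$ and each $\mathcal V_s$ to a point gives a functor $\mathcal C_{\ne\emptyset}\to\mathcal G$, which does not depend on $\sigma$.

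By (4.1), this collapse takes $\mathsf M_g$ to its quotient by the part of negative weight. So the map in (ii) factors as
$$H_{2g}^{BM}(Y')\to\widetilde H_{2g-1}(\mathcal C_{\ne\emptyset})\to\widetilde H_{2g-1}(\mathcal G)=\omega_0H_{2g}(\mathsf M_g)\to\mathcal U_g .$$
All three maps are independent of $\sigma$. The first is the projection onto $\mathrm{Gr}_0^W$ [De]. The last is surjective by Proposition 4.3. It remains to show that the middle map is surjective.

Let $\mathcal I$ be the category of nonzero projective $\mathcal O$-modules of rank $\le g$ and saturated injections. Let $e:\mathcal G\to\mathcal I$ send an object to the first entry of its first list. The functor $\mathcal C_{\ne\emptyset}\to\mathcal Z$, $c\mapsto Z_0$, is a homotopy equivalence. So the following two claims suffice.

*Claim 1: $e$ is a homotopy equivalence.* Let $\Lambda\in\mathcal I$ have rank $r$. An object of the comma category $\Lambda\backslash e$ consists of a set $I$, a concatenated list $(x_1,x_2,\dots)$, and an injection $\Lambda\to x_1$. Send it to
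$$\big(I\cup\{r\},\ (\Lambda,x_1/\Lambda,x_2,\dots),\ \mathrm{id}\big),$$
omitting $x_1/\Lambda$ if it is zero. This endofunctor has natural transformations both to the identity and to the constant functor at $(\{r\},(\Lambda),\mathrm{id})$. So the comma category is contractible, and Quillen's Theorem A applies.

*Claim 2: the functor $\mathcal Z\to\mathcal I$, $Z\mapsto\Lambda_Z$, is surjective on rational homology.* Every $\Lambda\in\mathcal I$ has a saturated isotropic embedding in $L_g$, which is unique up to $\Gamma$. Indeed, such an embedding splits off a hyperbolic summand $\Lambda\oplus\mathrm{Hom}(\Lambda,\mathfrak d^{-1})$, and perfect $\mathfrak d^{-1}$-valued alternating lattices are classified by their rank.

So $\Sigma$ induces a fan $\Sigma(\Lambda)$ on the convex cone $\bigcup_{\Lambda'\subset\Lambda}C(\Lambda')$, functorially in $\Lambda$. Let $\mathcal J$ be the category of pairs $(\Lambda,\tau)$, where $\tau\in\Sigma(\Lambda)$ has its interior in $C(\Lambda)$. Its morphisms are the saturated injections taking the first cone to a face of the second. Our functor factors as $\mathcal Z\to\mathcal J\to\mathcal I$.

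The comma category of $\mathcal J\to\mathcal I$ over $\Lambda$ is equivalent to the poset $\Sigma(\Lambda)\setminus\{0\}$. This poset is contractible. To see this, note that finitely many cones lie in their convex hull, which is a rational polyhedral cone, and is covered by finitely many cones of the fan by reduction theory [AMRT, II.4]. Hence $\mathcal J\to\mathcal I$ is a homotopy equivalence.

Automorphism groups in $\mathcal J$ are finite. So the rational homology of $\mathcal J$ is computed by the simplicial set of isomorphism classes of chains. By the uniqueness of embeddings, this simplicial set is the quotient by $\Gamma$ of the nerve of $\Sigma\setminus\{0\}$. Thus $H_*(\mathcal Z)\to H_*(\mathcal J)$ is the projection onto the coinvariants of the finite group $\Gamma/\Gamma(m)$, and it is surjective. ∎

## 6. Proofs of the main results

### Proof of Theorem A

If $S$ is smooth with smooth compactification $\bar S$, then $W_{-2g}H^{BM}_{2g}(S)$ is the image of $H_{2g}(\bar S)$ [De]. We shall use the following consequence of Lemma 2.2(a).

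**(U)** *Consider two maps from a mixed $\ell$-adic representation to the realization of $\mathcal P_g^\sigma$, both equivariant for an open subgroup of the Galois group. If they agree on $W_{-2g}$, they are equal.*

Indeed, the image of their difference has weights $>-2g$, so it cannot contain $\mathbb Q_\ell(g)$.

*Step 1: descent.* The group $\Gamma/\Gamma(m)$ acts on $X$ and preserves $c_g(V_\sigma)$. By (U), $\phi^\sigma$ is invariant under this group. It therefore factors through a map $\phi_g^\sigma:\mathcal H_g\to\mathcal P_g^\sigma$.

By a *test family* we mean a semi-abelian scheme $A'$ with $\mathcal O$-action over a smooth projective variety $\bar S/\bar k$, with the following property: over a dense open subset $S$ it is a principally polarized abelian scheme whose classifying map $S\to Y_g$ is proper. For every test family,
$$H_{2g}(\bar S)\to H_{2g}^{BM}(S)\to\mathcal H_g\xrightarrow{\phi^\sigma_g}\mathcal P_g^\sigma\quad\text{is evaluation of }c_g((\mathrm{Lie}\,A')_\sigma).\tag{6.1}$$
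To see this, replace $\bar S$ by a smooth projective generically finite cover that maps to $X$. The homology of the cover surjects onto that of $\bar S$. On the cover, $A'$ is the pullback of $A$, because homomorphisms of semi-abelian schemes over a normal base extend uniquely from a dense open subset [FC, I.2.7]. Now apply Proposition 5.1(i).

The conjugates of $\phi_g^\sigma$ under $\mathrm{Gal}(\bar k/k)$ also satisfy (6.1), so they equal $\phi_g^\sigma$ by (U). Regard $Y'$ as a $k$-scheme, and compose the normalized transfer $\mathsf M^c(Y_g)\to\mathsf M^c(Y')$ with the morphism of Proposition 5.1. This is a morphism over $k$. Its realization is the average of these conjugates, which is $\phi_g^\sigma$. Put $\phi=(\phi_g^\sigma)_\sigma$.

*Step 2: Hecke invariance.* A Hecke operator has the form $T=p_{2*}p_1^*/\deg p_1$, where $p_1,p_2:S\to Y_g$ are finite maps from a smooth variety which classify isogenous families. Both families extend to test families on a common $\bar S$. The isogeny extends too, and it identifies their Lie algebras.

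By (6.1), $\phi T=\phi$ on $W_{-2g}$, and hence everywhere by (U). So $\phi$ kills the Hecke-stable complement of $\mathcal H_{g,\mathrm{Eis}}$.

*Step 3: Chern numbers.* The classes $\lambda_\sigma^*$ are represented by invariant forms, so they are Eisenstein. They extend to $X$ as products of Chern classes of the bundles $V_{\sigma'}$.

On the Lagrangian Grassmannian, $\lambda_1\cdots\lambda_g$ has degree $\pm1$, we have $\lambda_g^2=0$, and the Euler characteristic is $2^g$. By Mumford's proportionality theorem [Mu], Chern numbers on $X$ are $\chi(Y')/2^{dg}$ times those on the compact dual. Harder's formula [Ha] gives
$$\chi(Y')=[\Gamma:\Gamma(m)]\prod_{i=1}^g\zeta_F(1-2i).$$
The geometric degree of $Y'\to Y_g$ is $[\Gamma:\Gamma(m)]/2$. So (6.1) gives, for $z\in\mathbb Q(g)$,
$$\phi_g^{\sigma'}(z\lambda_\sigma^*)=\delta_{\sigma\sigma'}\,v_g\,z,\qquad v_g=\pm2^{1-dg}\prod_{i=1}^g\zeta_F(1-2i)\ne0.\tag{6.2}$$

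*Step 4: the image of $\phi$ is $\mathcal E_g$.* We use induction on $g$, starting from $\mathcal H_0=\mathcal P_0=\mathbb Q$. By (6.2) in genus one, $\mathcal H_1$ contains a line $\mathbb Q(1)$ on which $\phi_1^{\sigma'}=\delta_{\sigma\sigma'}$. Together with the proper product map $Y_1\times Y_{g-1}\to Y_g$, this line defines a map $\mu_\sigma:\mathcal H_{g-1}(1)\to\mathcal H_g$. We claim that
$$\phi_g^{\sigma'}\mu_\sigma=\delta_{\sigma\sigma'}\,\phi_{g-1}^{\sigma}(1),$$
where we identify $\mathcal P_{g-1}(1)$ with $W_{-2}\mathcal P_g$. On $W_{-2g}$ this follows from (6.1) for the product family and the Whitney formula. It then holds everywhere by (U).

By induction, $\phi^\sigma_{g-1}$ is surjective. So the image of $\phi$ contains $\bigoplus_\sigma W_{-2}\mathcal P_g^\sigma$. By Proposition 5.1(ii), its image modulo this subspace is the diagonal copy of $\mathcal U_g$. Thus the image of $\phi$ is $\mathcal E_g$.

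By Steps 2 and 4, $\phi$ maps $\mathcal H_{g,\mathrm{Eis}}$ onto $\mathcal E_g$. Proposition 3.3 shows that this map is bijective, and it also gives the vanishing statement. ∎

### Proof of Theorem B

A primitive element $\xi\in E_g\subset\mathcal U_g$ defines a subobject of $\mathcal P_g$ which is an extension of $\mathbb Q\xi$ by $\mathbb Q(g)$, with class $\pm\xi$. The fibre product of its conjugates is a subobject of $\mathcal E_g$. In its Hodge realization, the lift of $\xi$ to $\mathrm{Fil}^0$ differs from a rational lift by $\pm(r_\sigma(\xi))_\sigma$. By (6.2), this vector is the image under $\phi$ of $\pm v_g^{-1}\sum_\sigma r_\sigma(\xi)\lambda_\sigma^*$. This proves (a).

Part (b) follows from Theorem A and Lemma 2.2(b). ∎

### Proof of Corollary C

An object $V$ with weights in $[-2g,0]$ embeds in $\bigoplus_{j=0}^g\omega_j(V)\otimes\mathcal P_j$, and $\mathcal P_j\subset\mathcal P_g(j-g)$. Since $\mathcal P_g^\sigma$ is a quotient of $\mathcal E_g$, this proves (a).

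For $F=\mathbb Q$ we have $k=\mathbb Q$, $\mathcal E_g=\mathcal P_g$ and $N-g=g(g-1)/2$. So (b) follows from Theorem A and (6.2).

In this case $\phi$ also respects de Rham structures over $\mathbb Q$. A multiple zeta value of weight $w$ is a period of an object of $MT(\mathbb Z)$ with weights in $[0,2w]$ [DG]. So (c) follows from (a). ∎
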